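\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{problem*}{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{Inverse problems for hyperbolic equations with one point source: uniqueness and Lipschitz stability from multiple reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the recovery of a potential in the wave equation from the wave emitted by one point source. When the medium lies in a reflecting cavity, we prove that, for almost every position of the source, a record of this wave on an arbitrarily small open set determines every smooth compactly supported potential. The cavity may be any polyhedron in any dimension, and several classes of curved cavities are also allowed. No smallness, sign, analyticity or genericity condition is imposed on the potential. In three dimensions, with distant walls, we obtain Lipschitz stability from a record of finite length. In free space, we prove uniqueness for all potentials that are smooth on an unknown convex polytope and jump to zero across its boundary. The proofs use Poincar\'e recurrence to show that the data fix the whole Taylor series of the X-ray transform with respect to the position of the source.
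\end{abstract}

\section{Introduction}

This paper concerns a coefficient inverse problem for the wave equation, and the associated inverse source problem, when the data come from a single experiment. The medium is initially at rest and is excited once, at one point.

The main tool for problems with one measurement is the method of Bukhgeim and Klibanov \cite{BK}. For a source of the form $p(x)h(x,t)$, it gives uniqueness and Lipschitz stability for $p$; see \cite{IY}. Nguyen \cite{N} combined it with the quasi-reversibility method and obtained a reconstruction with a Lipschitz-like rate. These results require that $h(x,0)$ vanish nowhere in the domain. In the coefficient inverse problem, this means that the wave must already be present everywhere inside the unknown medium when the experiment begins. Replacing that assumption by an external point source or plane wave is a long-standing question.

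Let us review what is known. Stefanov \cite{St} proved generic uniqueness for one plane wave. Rakesh and Salo \cite{RS} determined every smooth potential from two waves, for example two opposite plane waves. The case of one plane wave is listed as unsolved in \cite{ORS}. For one point source in $\R^3$, Klibanov, Li and Niu \cite{KLN} proved uniqueness and Lipschitz stability after replacing time derivatives by finite differences. Another approach builds infinitely many experiments into one source. Helin, Lassas and Oksanen \cite{HLO} use a dense sequence of point sources, and Feizmohammadi and Kian \cite{FK} construct a universal source for time-dependent potentials. For polyhedral scatterers, corner scattering \cite{BPS} gives the shape from one wave \cite{HSV}, and also certain piecewise constant media \cite{BL}.

We keep the exact equation and one ordinary point source, and we make use of reflections. There are three results.
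\begin{enumerate}
\item In any polyhedral cavity, and in the curved cavities described in Section \ref{sec problem}, almost every point source determines all smooth compactly supported potentials (Theorem \ref{thm unique}). The exceptional positions do not depend on the potential, and the receiver may be arbitrarily small.
\item In three dimensions, if the walls are far enough from the source, a finite record gives a Lipschitz estimate (Theorem \ref{thm stable}).
\item In $\R^d$, with no walls, almost every point source determines a potential which is smooth on a convex polytope and jumps across its boundary (Theorem \ref{thm free}). Here the unknown body serves as its own cavity.
\end{enumerate}
The problem in free space for potentials that are smooth everywhere is not settled here.

The idea is the following. The data give the integrals of the potential along the reflected rays issued from the source. These rays form a null set of lines, and we do not assume that this set is dense. However, almost every ray comes back close to its initial state, and it does so with a different wave front. We deduce that the smooth functions vanishing on this set of lines form a class which is \emph{closed under differentiation}. Thus one source gives the same line integrals as multipole sources of all orders. The last step is the moment argument that Hamaker, Smith, Solmon and Wagner \cite{HSSW} used for infinitely many X-ray sources. Testing one wave against Gaussian beams appears in \cite{HLO}. The physical principle that a cavity can replace an array of transducers is familiar from the time reversal experiments of Draeger and Fink \cite{DF}.

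Section \ref{sec problem} formulates the problems. Section \ref{sec identity} derives an identity along reflected rays, and Section \ref{sec rec} contains the recurrence argument. Uniqueness and stability in a cavity are proved in Section \ref{sec main}, and the free space problem is treated in Section \ref{sec free}. Some remarks close the paper.

\section{The problem statement}\label{sec problem}

Let $d\ge2$, let $\Omega\Subset\Omega_1$ be open balls, and let $G\Supset\Omega_1$ be a bounded Lipschitz domain with piecewise smooth boundary. The smooth pieces of $\partial G$ are called walls. The source is a point $x_0\in\Omega_1\setminus\overline\Omega$, and the receiver is a nonempty open set $\omega\subset G\setminus\overline\Omega$. For a real bounded potential $a$ with compact support in $\Omega$, put $\Box=\partial_t^2-\Delta$ and $L_a=\Box-a$. Let $u_a$ solve
\begin{equation}\label{forward}
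\left\{\begin{array}{rcll}
L_au_a&=&\delta(x-x_0)\delta(t)&\mbox{in }G\times\R,\\
u_a&=&0&\mbox{on }\partial G\times\R,\\
u_a&=&0&\mbox{for }t<0.
\end{array}\right.
\end{equation}

\begin{problem*}[Coefficient Inverse Problem]
Determine $a$ from $u_a|_{\omega\times(0,\infty)}$.
\end{problem*}

\begin{problem*}[Inverse Source Problem]
Let $w$ solve
\begin{equation}\label{isp}
L_{a_1}w=p(x)u_{a_2}(x,t),\qquad w|_{\partial G\times\R}=0,\qquad w|_{t<0}=0.
\end{equation}
Determine $p$, supported in $\Omega$, from $w|_{\omega\times(0,\infty)}$.
\end{problem*}

If $p=a_1-a_2$, then $w=u_{a_1}-u_{a_2}$. So uniqueness in the second problem, for all $a_1$ and $a_2$, implies uniqueness in the first. Note that the factor $h=u_{a_2}$ is identically zero in $\Omega$ for small $t$.

These solutions are defined by duality. Let $\calR_a\varphi$ be the Dirichlet solution of $L_az=\varphi$ which vanishes for large $t$. Then
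\begin{equation}\label{dual}
\langle u_a,\varphi\rangle=(\calR_a\varphi)(x_0,0),\qquad
\langle w,\varphi\rangle=\big(\calR_{a_2}(p\,\calR_{a_1}\varphi)\big)(x_0,0).
\end{equation}
Let $V_0\Subset G\setminus\overline\Omega$ be a ball about $x_0$, and let $\varphi=0$ for $t\ge T$. Apply the energy estimate to the time derivatives of $z=\calR_a\varphi$, and then interior elliptic regularity to $\Delta z=z_{tt}-\varphi$ in $V_0$. For some $N=N(d)$, this gives
\begin{equation}\label{apriori}
|z(x_0,0)|+\sum_{k\le N}\|\partial_t^kz\|_{L^2(G\times(0,T))}
\le C\sum_{k\le N}\|\partial_t^k\varphi\|_{L^2(G\times(0,T))}+C\|\varphi\|_{H^N(V_0\times(0,T))}.
\end{equation}
Hence $w\in H^{-N}(\omega\times(0,T))$, and it depends continuously on $a_1,a_2,p\in L^\infty$.

The distribution $w$ satisfies $\Box w=0$ outside $\overline\Omega\times\R$, and it vanishes for $t<\operatorname{dist}(x_0,\Omega)$. Since $G\setminus\overline\Omega$ is connected, Holmgren's theorem shows that
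\begin{equation}\label{holmgren}
w=0\mbox{ in }\omega\times(0,\infty)\quad\Longrightarrow\quad w=0\mbox{ in }(G\setminus\overline\Omega)\times\R.
\end{equation}
Statements \eqref{dual}--\eqref{holmgren} hold for $G=\R^d$ as well.

We now describe the cavities. A billiard ray is \emph{regular} if it meets $\partial G$ only transversally, at interior points of walls, and finitely many times in each bounded time interval. Almost every ray is regular for all time, and the billiard flow $\Phi_t(x,\theta)=(x(t),\theta(t))$ preserves the Lebesgue measure on $G\times S^{d-1}$; see \cite[Chapter 6]{CFS}. Along a regular ray, define the linear maps
\[
Y(t)=\partial_\theta x(t),\quad Y'(t)=\partial_\theta\theta(t)\ :\ \theta^\perp\to\theta(t)^\perp .
\]
Where it exists, $Y'Y^{-1}$ is the curvature of the wave front emitted from $x$. We call $(x,\theta)$ \emph{good} if its ray is regular and there are times $t_j\to\infty$ and a constant $C$ such that
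\begin{equation}\label{good}
\Phi_{t_j}(x,\theta)\to(x,\theta),\qquad |Y'(t_j)v|\le C|Y(t_j)v|\quad\mbox{for all }v\in\theta^\perp .
\end{equation}
In words, the ray returns but the front does not refocus.

\begin{Definition}\label{def adm}
The cavity $G$ is admissible if one of the following holds:
\begin{enumerate}
\item[(i)] almost every $(x,\theta)\in\Omega_1\times S^{d-1}$ is good;
\item[(ii)] $d=2$ and the periodic points of $\Phi_t$ form a null set.
\end{enumerate}
\end{Definition}

Condition (ii) holds for strictly convex analytic domains \cite{SV} and for generic smooth domains \cite{PS}. The next proposition supplies examples of (i).

\begin{Proposition}\label{prop examples}
The cavity $G$ is admissible in each of the following cases.
\begin{enumerate}
\item[(a)] Every wall is flat or concave, that is, the billiard is semi-dispersing. This includes every polyhedron, convex or not.
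\item[(b)] The billiard is hyperbolic: almost everywhere, the transversal variations have an Oseledets splitting $E^u\oplus E^s$ with nonzero Lyapunov exponents.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) The quantity $Yv\cdot Y'v$ is zero at $t=0$. Between reflections, $Y'$ is constant and $(Yv\cdot Y'v)'=|Y'v|^2$. A flat wall leaves the quantity unchanged, and a concave wall does not decrease it \cite{SC}. Let $\sigma=\operatorname{dist}(\Omega_1,\partial G)$. If $t\ge\sigma$ and $x(t)\in\Omega_1$, there is no reflection in $(t-\sigma,t)$. Therefore $Yv\cdot Y'v\ge\sigma|Y'v|^2$, and $|Y'v|\le\sigma^{-1}|Yv|$. The Poincar\'e recurrence theorem now gives \eqref{good}.

(b) Write a transversal variation as $(\xi,\xi')$, where $\xi$ is the variation of position, and put $V=\{\xi=0\}$. The spaces $E^u$ and $E^s$ are Lagrangian, and free flight acts by $(\xi,\xi')\mapsto(\xi+t\xi',\xi')$. If the matrices $(A,A')$ give a basis of a Lagrangian space, the polynomial $\det(A+tA')$ is nonzero at $t=i$, so it has finitely many roots. By Fubini's theorem, $E^u$ and $E^s$ are transversal to $V$ almost everywhere.

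Since $V\cap E^s=0$, the distance from $D\Phi_tV$ to $E^u(\Phi_t(x,\theta))$ tends to zero. By the theorems of Lusin and Poincar\'e, almost every point has returns $\Phi_{t_j}(x,\theta)\to(x,\theta)$ along which $E^u$ converges to $E^u(x,\theta)$. Thus $D\Phi_{t_j}V=\{(Y(t_j)v,Y'(t_j)v)\}$ converges to a space transversal to $V$. This implies \eqref{good}.
\end{proof}

\section{An identity along reflected rays}\label{sec identity}

\begin{Proposition}\label{prop ray}
Let $a_1,a_2,p\in C_c^\infty(\Omega)$, and suppose that the solution of \eqref{isp} vanishes in $\omega\times(0,\infty)$. Let $\gamma$ be a ray, regular on $[0,s]$, with $\gamma(0)=x_0$ and $\gamma(s)\in G\setminus\overline\Omega$. Then
\[
\int_0^sp(\gamma(t))\,dt=0 .
\]
\end{Proposition}

\begin{proof}
We use reflected Gaussian beams \cite{R}. Each straight piece of $\gamma$ carries a complex phase $\phi$ such that $\phi=0$, $\phi_t=-1$ and $\nabla\phi=\dot\gamma$ on the piece. Its imaginary part is bounded below by a positive multiple of the squared distance to the line of the piece, and $\phi_t^2-|\nabla\phi|^2$ vanishes on the piece to any prescribed order. At a reflection point, the restrictions of the two phases to $\partial G\times\R$ agree to that order. We have
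\[
L_a(e^{i\lambda\phi}A)=e^{i\lambda\phi}\big(\lambda^2(|\nabla\phi|^2-\phi_t^2)A+i\lambda\calT A+L_aA\big),\qquad
\calT=2\phi_t\partial_t-2\nabla\phi\cdot\nabla+\Box\phi .
\]
Let $Z$ and $W$ be the sums over the pieces of $e^{i\lambda\phi}\sum_{k\le M}\lambda^{-k}A_k$ and $e^{i\lambda\phi}\sum_{k\le M}\lambda^{-k}B_k$, respectively. The amplitudes are supported in thin tubes. To high order on the ray, they solve
\[
i\calT A_k=-L_{a_1}A_{k-1},\qquad i\calT B_k=-L_{a_2}B_{k-1}+pA_{k-1},\qquad A_{-1}=B_{-1}=0 .
\]
These are linear ordinary differential equations for Taylor coefficients. We solve them backward from $t=s$, starting with $A_0=1$ and $B_k=0$. At each reflection, we require the boundary traces of the two amplitudes to be opposite to high order. Given $n$, the orders can be chosen so that $L_{a_1}Z$, $L_{a_2}W-pZ$ and the boundary traces of $Z$ and $W$ are $O(\lambda^{-n})$ in $C^n$.

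On the ray, $\calT=-2\frac{d}{dt}+\Box\phi$, $A_0\neq0$ and $B_0=0$. Hence $-2i\frac{d}{dt}(B_1/A_0)=p$. The quotient $B_1/A_0$ is continuous at reflections, so
\begin{equation}\label{W}
W(x_0,0)=\frac{A_0(x_0,0)}{2i\lambda}\int_0^sp(\gamma(t))\,dt+O(\lambda^{-2}).
\end{equation}

Choose $\epsilon>0$ so that $Z(\cdot,t)$ is supported in $G\setminus\overline\Omega$ and $W(\cdot,t)=0$ for $s-\epsilon\le t\le s$. Let $\chi(t)$ be smooth, equal to $1$ for $t\le s-\epsilon$ and to $0$ for $t\ge s-\epsilon/2$. Put $\varphi=[\partial_t^2,\chi]Z$. By \eqref{holmgren}, $\langle w,\varphi\rangle=0$.

The boundary traces of $Z$ and $W$ are supported in the interiors of walls, and we remove them by subtracting equally small extensions. Two applications of \eqref{apriori}, with $n$ large, then show that we may replace $\calR_{a_1}\varphi$ by $\chi Z$ and $\calR_{a_2}(p\chi Z)$ by $W$ in \eqref{dual}, with an error $O(\lambda^{-2})$. Thus $W(x_0,0)=O(\lambda^{-2})$, and \eqref{W} gives the claim.
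\end{proof}

\section{Recurrence and the X-ray transform}\label{sec rec}

Choose Euclidean coordinates $x=(y,z)\in\R^{d-1}\times\R$ with $x_0=0$ and $\overline\Omega\subset\{z>0\}$. The pair $(y,\eta)$ denotes the line $\{(y+z\eta,z):z\in\R\}$, oriented by increasing $z$. Let
\[
\Pi=\{(y,\eta):(y,0)\in\Omega_1,\ \eta\in\R^{d-1}\}.
\]
Let $\calO\subset\Pi$ consist of those $(y,\eta)$ for which some ray from $x_0$, regular up to that moment, passes through $(y,0)$ in the direction of $(\eta,1)$. In particular, $\calO$ contains the pencil $\{y=0\}$.

\begin{Proposition}\label{prop flat}
Let $G$ be admissible. For almost every $x_0\in\Omega_1\setminus\overline\Omega$, the following is true. If $U\subset\Pi$ is open and $I\in C^\infty(U)$ vanishes on $\calO\cap U$, then all derivatives of $I$ vanish on $\calO\cap U$.
\end{Proposition}

\begin{proof}
{\bf Step 1.} We show that $dI(0,\eta)=0$ whenever $I$ is smooth near $(0,\eta)$ and vanishes on $\calO$ there. Since $I(0,\cdot)=0$, we have $\partial_\eta I(0,\eta)=0$. By continuity, it is enough to treat $\partial_yI$ for almost every $\eta$.

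Assume first Definition \ref{def adm}(i). By Fubini's theorem, for almost every $x_0$ almost every direction is good. Fix such a direction $\eta$. At times $t_j+o(1)$, its ray crosses $\{z=0\}$ at points $(y_j,\eta_j)\to(0,\eta)$. Rays from $x_0$ with nearby directions are also regular up to that crossing, so they give points of $\calO$. A variation $v$ of the initial direction therefore gives the velocity $(\dot y,\dot\eta)$ of a curve in $\calO$ through $(y_j,\eta_j)$.

At the crossing, $Yv$ is the orthogonal projection of $(\dot y,0)$ onto the plane normal to the ray. Hence $|Yv|\le|\dot y|$. Also, $|\dot\eta|\le C|Y'v|$. The inequality in \eqref{good} survives the time shift $o(1)$, with a larger constant. So $|\dot\eta|\le C|\dot y|$, with $C$ independent of $j$. The map $v\mapsto(\dot y,\dot\eta)$ is injective, because the flow is a local diffeomorphism. Its range is thus the graph $\dot\eta=B_j\dot y$ of a matrix with $|B_j|\le C$. It follows that
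\[
\partial_yI(y_j,\eta_j)+B_j^T\partial_\eta I(y_j,\eta_j)=0 .
\]
Letting $j\to\infty$ gives $\partial_yI(0,\eta)=0$.

Assume now Definition \ref{def adm}(ii). A regular ray has only countably many transversal self-intersections. By Fubini's theorem along lines, for almost every $(x,\theta)$ the ray never passes through $x$ in a direction other than $\pm\theta$. Almost every $(x,\theta)$ is also recurrent and not periodic. Hence, for almost every $x_0$ and almost every $\eta$, there are points $(y_j,\eta_j)\in\calO$ tending to $(0,\eta)$ with $y_j\ne0$. Here $y$ is a scalar, and $I(y_j,\eta_j)=I(0,\eta_j)=0$. Rolle's theorem gives $\partial_yI(0,\eta)=0$.

\noindent{\bf Step 2.} Let $\zeta\in\calO\cap U$ be reached by the ray which starts at $(0,\eta)$. Following the nearby rays forward gives a diffeomorphism $P$ from a neighborhood of $(0,\eta)$ in $\Pi$ onto a neighborhood of $\zeta$. It maps points of $\calO$ to points of $\calO$. Step 1 applies to $I\circ P$, and so $dI(\zeta)=0$.

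Thus every first derivative of $I$ again vanishes on $\calO\cap U$. The proposition follows by induction on the order.
\end{proof}

For $p\in L^\infty$ with support in $\Omega$, define
\begin{equation}\label{JM}
J(y,\eta)=\int p(y+z\eta,z)\,dz,\qquad M_j(\eta)=\int z^{-j}p(z\eta,z)\,dz .
\end{equation}
In the sense of distributions in $(y,\eta)$, we have
\begin{equation}\label{moment}
\partial_y^\beta J(y,\eta)=\partial_\eta^\beta\int z^{-|\beta|}p(y+z\eta,z)\,dz .
\end{equation}

\begin{Lemma}[cf.\ \cite{HSSW}]\label{lem moment}
Let $p\in C_c^\infty(\Omega)$. If $\partial_y^\beta J(0,\eta)=0$ for all $\beta$ and $\eta$, then $p=0$.
\end{Lemma}

\begin{proof}
By \eqref{moment}, all derivatives of order $j$ of $M_j$ vanish. So $M_j$ is a polynomial. It has compact support, hence $M_j=0$. For each $\eta$, the function $z\mapsto p(z\eta,z)$ is therefore orthogonal to all polynomials in $1/z$ on a compact subinterval of $(0,\infty)$. It vanishes by the Weierstrass theorem.
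\end{proof}

\section{Uniqueness and Lipschitz stability in a cavity}\label{sec main}

\subsection{The main results}

\begin{Theorem}\label{thm unique}
Let $d\ge2$ and let $G$ be admissible, for instance any polyhedron. There is a set $X\subset\Omega_1\setminus\overline\Omega$ of full measure, depending only on the domains, such that the following hold for every $x_0\in X$, every nonempty open set $\omega\subset G\setminus\overline\Omega$ and all $a_1,a_2,p\in C_c^\infty(\Omega)$.
\begin{enumerate}
\item[(a)] If the solution of \eqref{isp} vanishes in $\omega\times(0,\infty)$, then $p=0$.
\item[(b)] If $u_{a_1}=u_{a_2}$ in $\omega\times(0,\infty)$, then $a_1=a_2$.
\end{enumerate}
\end{Theorem}

For the stability result, let $d=3$. Put
\[
r=|x-x_0|,\qquad r_1=\max_{\overline\Omega}r,\qquad T_0=r_1+3\operatorname{diam}\Omega,
\]
and
\[
Q=\{(x,t):x\in\overline\Omega,\ r\le t\le T_0\},\qquad S=Q\cap(\partial\Omega\times\R).
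\]
Fix a compact set $K\subset\Omega$ and arbitrary numbers $\mu_k>0$. Let $\mathcal A$ be the set of smooth potentials supported in $K$ with $\|a\|_{C^k}\le\mu_k$ for all $k$.

If $\operatorname{dist}(x_0,\partial G)>T_0$, then $u_a$ agrees with the free space solution for $t\le T_0$. The progressing wave expansion \cite{Ro} gives, with $H$ the Heaviside function,
\begin{equation}\label{prog}
u_a=\frac{\delta(t-r)}{4\pi r}+H(t-r)v_a,\qquad
v_a(x,r)=\frac1{8\pi r}\int_0^ra\Big(x_0+s\frac{x-x_0}{r}\Big)ds .
\end{equation}
The functions $v_a$, $a\in\mathcal A$, form a bounded subset of $C^\infty(Q)$. We measure the difference of the early lateral Cauchy data by
\[
\delta_m=\|v_{a_1}-v_{a_2}\|_{H^{m+1}(S)}+\|\partial_\nu(v_{a_1}-v_{a_2})\|_{H^m(S)} .
\]

\begin{Theorem}\label{thm stable}
Let $d=3$, let $G$ be admissible, and let $x_0\in X$ satisfy $\operatorname{dist}(x_0,\partial G)>T_0$. There are finite numbers $m$, $T$ and $C$, depending only on $G,\Omega,\omega,x_0$ and $\mathcal A$, such that
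\begin{equation}\label{lip}
\|a_1-a_2\|_{L^2(\Omega)}\le C\big(\delta_m+\|u_{a_1}-u_{a_2}\|_{H^{-N}(\omega\times(0,T))}\big)
\quad\mbox{for all }a_1,a_2\in\mathcal A .
\end{equation}
\end{Theorem}

\subsection{The proof of Theorem \ref{thm unique}}

Let $X$ be the set given by Proposition \ref{prop flat}. It suffices to prove (a). Take $(y,\eta)\in\calO$. A regular ray from $x_0$ reaches $(y,0)$ at some time $s_1$, and then follows the line $(y,\eta)$ until it meets $\partial\Omega_1$ at a time $s_2$. Both points lie in $G\setminus\overline\Omega$, and the segment between them contains the whole intersection of the line with $\Omega$. Proposition \ref{prop ray}, applied with $s=s_1$ and $s=s_2$, gives $J(y,\eta)=0$.

So the smooth function $J$ vanishes on $\calO$. By Proposition \ref{prop flat}, all its derivatives vanish on $\{y=0\}$. Lemma \ref{lem moment} gives $p=0$. \qed

\subsection{The proof of Theorem \ref{thm stable}}

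The constants below are uniform for $a_1,a_2\in\mathcal A$. Put $p=a_1-a_2$. On $Q$, the function $w=v_{a_1}-v_{a_2}$ satisfies $L_{a_1}w=pv_{a_2}$. Define $w_k(x)=(\partial_t^kw)(x,r(x))$.

\noindent{\bf Step 1.} For $f\in C^\infty(Q)$, let $F=\|L_{a_1}f\|_{L^2(Q)}+\|f\|_{H^1(S)}+\|\partial_\nu f\|_{L^2(S)}$. We claim that
\begin{equation}\label{cone}
\|f(\cdot,r(\cdot))\|_{H^1(\Omega)}\le CF .
\end{equation}
The interval $(r_1,T_0)$ is longer than $2\operatorname{diam}\Omega$. Hence the Lipschitz estimate for the lateral Cauchy problem \cite{KM,K} gives $\|f\|_{H^1(\Omega\times(r_1,T_0))}\le CF$. Let
\[
E(s)=\int_{\Omega\cap\{r<s\}}(f_t^2+|\nabla f|^2+f^2)(x,s)\,dx .
\]
There is $t_*\in(r_1,T_0)$ with $E(t_*)\le CF^2$. Integrating $2f_t(\Box f+f)$ over $\{x\in\Omega,\ \max(r,s)<t<t_*\}$, we get
\[
E(s)+\int_{\Omega\cap\{r>s\}}\big(|\nabla f+f_t\nabla r|^2+f^2\big)(x,r)\,dx\le CF^2+C\int_s^{t_*}E(t)\,dt .
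\]
By Gr\"onwall's inequality, $E\le CF^2$ on $[0,t_*]$. Taking $s=0$ proves \eqref{cone}. With $f=\partial_t^kw$, we obtain
\begin{equation}\label{base}
\|w_k\|_{H^1(\Omega)}\le C_k(\|p\|_{L^2}+\delta_k).
\end{equation}

\noindent{\bf Step 2.} The chain rule and \eqref{prog} give
\begin{equation}\label{chain}
\Delta w_k=2\partial_rw_{k+1}+\frac2rw_{k+1}-a_1w_k-p\,(\partial_t^kv_{a_2})(x,r),\qquad p=8\pi\partial_r(rw_0).
\end{equation}
We claim that, for all $l\ge1$, $k\ge0$ and $\Omega'\Subset\Omega$,
\[
\|w_k\|_{H^l(\Omega')}\le C(\|p\|_{L^2}+\delta_{k+l-1}).
\]
For $l=1$ this is \eqref{base}. Assume it for some $l$. Since $p$ is supported in $K$, the second identity in \eqref{chain} bounds $p$ in $H^{l-1}$. The right hand side of the first identity is then locally bounded in $H^{l-1}$ by $C(\|p\|_{L^2}+\delta_{k+l})$. Interior elliptic regularity gives the claim for $l+1$. In particular,
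\begin{equation}\label{smooth}
\|p\|_{H^l}\le C_l(\|p\|_{L^2}+\delta_l)\quad\mbox{for every }l .
\end{equation}

\noindent{\bf Step 3.} Suppose that the theorem is false. Then, for each integer $n$, some pair $a_1^n,a_2^n\in\mathcal A$ violates \eqref{lip} with $m=T=C=n$. Put $p^n=(a_1^n-a_2^n)/\|a_1^n-a_2^n\|_{L^2}$. By \eqref{smooth}, $\|p^n\|_{H^l}\le2C_l$ for $n\ge l$. Along a subsequence, $(a_1^n,a_2^n,p^n)$ converges in $C^\infty$ to a triple $(a_1,a_2,p)$ supported in $K$, with $\|p\|_{L^2}=1$.

The solution of \eqref{isp} for $(a_1^n,a_2^n,p^n)$ has norm less than $1/n$ in $H^{-N}(\omega\times(0,n))$. By continuity, the solution for the limit triple vanishes in $\omega\times(0,\infty)$. Theorem \ref{thm unique}(a) gives $p=0$, a contradiction. \qed

\section{One point source in free space}\label{sec free}

In this section $G=\R^d$, $d\ge2$, and $x_0\in\R^d\setminus\overline\Omega$.

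\subsection{The result}

Let $\mathcal P$ be the class of potentials $a=\alpha\mathbf 1_D$, where $D\subset\Omega$ is a compact convex polytope with nonempty interior, and $\alpha\in C^\infty(D)$ is real and has no zeros on $\partial D$. Inside $D$, the function $\alpha$ is arbitrary.

\begin{Theorem}\label{thm free}
For each such polytope $D_1$, almost every $x_0\in\R^d\setminus\overline\Omega$ has the following property. If $a_1=\alpha_1\mathbf 1_{D_1}$ and $a_2=\alpha_2\mathbf 1_{D_2}$ belong to $\mathcal P$, and $u_{a_1}=u_{a_2}$ in $\omega\times(0,\infty)$ for some nonempty open set $\omega\subset\R^d\setminus\overline\Omega$, then $D_1=D_2$ and $\alpha_1=\alpha_2$.
\end{Theorem}

We need two terms of the reflection coefficient at a facet. Consider waves $e^{i\lambda(\theta\cdot x-t+c)}\sum_k\lambda^{-k}A_k$ whose amplitudes satisfy
\begin{equation}\label{transport}
2i(\partial_t+\theta\cdot\nabla)A_k=L_aA_{k-1},\qquad A_{-1}=0 .
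\end{equation}
Let such a wave be given on one side of a facet with inner unit normal $\nu$, and let $\kappa=\theta\cdot\nu\ne0$. On the same side we add a wave with the reflected phase and amplitudes $B_k$. On the other side we put a wave with the original phase and amplitudes $C_k$. Continuity of the field and of its normal derivative means that, on the facet,
\begin{equation}\label{match}
C_k=A_k+B_k,\qquad B_0=0,\qquad 2i\kappa B_{k+1}=\partial_\nu(A_k+B_k-C_k).
\end{equation}
Together with the transport equations, this determines all $B_k$ and $C_k$.

\begin{Lemma}\label{lem refl}
We have $B_0=B_1=0$, and $C_0=A_0$, $C_1=A_1$ on the facet. If the given wave is inside $D$, then on the facet
\begin{equation}\label{B23}
B_2=\frac{\alpha A_0}{4\kappa^2},\qquad
B_3=\frac1{4\kappa^2}\Big(\alpha A_1-\frac{A_0\,\partial_\nu\alpha}{2i\kappa}\Big)+\rho,
\end{equation}
where $\rho$ depends only on $\theta$, on $A_0$ and on the restriction of $\alpha$ to the facet.
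\end{Lemma}

\begin{proof}
Extend the potential of each side smoothly across the facet, and put $E_k=A_k-C_k$. The functions $A_0$ and $C_0$ solve the same transport equation with the same data. So $E_0=0$, and \eqref{match} gives $B_1=0$. This proves the first assertion.

Let the given wave be inside $D$. Write $\partial_t+\theta\cdot\nabla=\kappa\partial_\nu+X'$, where $X'$ is tangent to the facet in space-time. Then
\[
2i(\kappa\partial_\nu+X')E_1=-\alpha A_0,\qquad 2i(\kappa\partial_\nu+X')E_2=\Box E_1-\alpha A_1,
\]
and $E_1=0$, $E_2=-B_2$ on the facet. Hence $\partial_\nu E_1=-\alpha A_0/(2i\kappa)$ there, and \eqref{match} gives $B_2$. Let $\equiv$ denote equality on the facet up to terms of the type $\rho$. Differentiating the first equation in the direction $\nu$, we find
\[
\Box E_1=-\partial_\nu^2E_1\equiv\frac{A_0\,\partial_\nu\alpha}{2i\kappa}.
\]
Since $B_2$ solves a homogeneous transport equation, $X'B_2\equiv0$ and $\partial_\nu B_2\equiv0$. Therefore $2i\kappa B_3\equiv\partial_\nu E_2\equiv(\Box E_1-\alpha A_1)/(2i\kappa)$, which is \eqref{B23}.
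\end{proof}

\subsection{The proof of Theorem \ref{thm free}}

\noindent{\bf Step 1.} We show that $D_1=D_2$. This is a corner scattering statement as in \cite{BPS,HSV}. We include a short proof by blow-up, in the spirit of \cite{SS}.

For large $\tau>0$, the Laplace transform $v_j=(\tau^2-\Delta-a_j)^{-1}\delta_{x_0}$ of $u_{a_j}$ is positive, and it is $C^1$ away from $x_0$. The complement of the union of two compact convex sets is connected. By analyticity, $f=v_1-v_2$ vanishes outside $D_1\cup D_2$.

If $D_1\neq D_2$, one of them, say $D_1$, has a vertex outside the other. Take this vertex as the origin, and let $\Gamma$ be the cone of $D_1$ there. Near the origin, $f=0$ outside $\Gamma$ and $\Delta f=g\mathbf 1_\Gamma$, where $g=\tau^2f-\alpha_1v_1$ is continuous and $g(0)\neq0$.

The function $m(s)=s^{-2}\sup_{|x|\le s}|f|$ is bounded on a small interval $(0,s_0]$. Otherwise, choose $s_j\to0$ with $m(s_j)=\max_{[s_j,s_0]}m\to\infty$. The functions $f(s_jx)/(s_j^2m(s_j))$ are bounded by $\max(1,|x|^2)$ for $|x|\le s_0/s_j$, and their Laplacians tend to zero uniformly. A subsequence converges locally uniformly to a nonzero harmonic function which vanishes outside $\Gamma$. This is impossible.

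Hence a sequence $s_j^{-2}f(s_jx)$, with $s_j\to0$, converges in $C^1_{\rm loc}$ to a function $f_0$ such that $\Delta f_0=g(0)\mathbf 1_\Gamma$ and $f_0=0$ outside $\Gamma$. For each facet of $\Gamma$, with normal $\nu$, uniqueness in the Cauchy problem gives $f_0=\frac12g(0)(\nu\cdot x)^2$ throughout $\Gamma$. Two nonparallel facets give a contradiction.

From now on, $D=D_1=D_2$ and $p=a_1-a_2$.

\noindent{\bf Step 2.} Let a ray leave $x_0$ in a direction $\theta_0$ and enter $D$ at $P_0$ at time $t_0$. Continue it as a billiard ray inside $D$, with reflection points $P_1,P_2,\dots$ at times $t_1,t_2,\dots$. Let $\theta_m$ be the direction of the chord $[P_m,P_{m+1}]$, and let $\kappa_m=\theta_m\cdot\nu(P_m)>0$. We claim that, if $P_0,\dots,P_{n+1}$ are interior points of facets, then
\begin{equation}\label{chords}
\int_{[P_0,P_1]}p\,ds=0,\qquad
\int_{[P_m,P_{m+1}]}p\,ds=\frac{\partial_\nu p(P_m)}{\kappa_m\alpha_1(P_m)}\quad(1\le m\le n).
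\end{equation}

Let $\gamma$ be the path which makes the first $n$ reflections, leaves $D$ through $P_{n+1}$, and ends outside $\overline\Omega$. At its end, start a wave in a thin tube about $\gamma$, with $A_0=1$ on $\gamma$ and with the same final amplitudes for both potentials. Continue it backward in time by \eqref{transport} and \eqref{match}. At each $P_m$, one of the two new waves follows $\gamma$. The other is a side wave, which travels in a direction $\theta'$ different from that of $\gamma$ just before $t_m$.

The side waves do not contribute at $(x_0,0)$. For $m\ge1$, the side wave lies outside $D$ and never meets $D$ again. At $t=0$ it is near $P_m-t_m\theta'$. This point is not $x_0$, since otherwise $|P_m-x_0|=t_m$ and $\gamma$ would be straight on $[0,t_m]$ with direction $\theta'$. For $m=0$, the central ray of the side wave satisfies $|x-x_0|>t$ for $t<t_0$. We cut this wave off before it meets the next facet. By finite speed of propagation, the error does not affect the point $(x_0,0)$.

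Truncate the expansions at a high order $M$. The remaining jump of the normal derivative is $O(\lambda^{-M})$. We remove it by adding, on one side of the facet, a term proportional to the distance to the facet. Cut off in time at the end of $\gamma$, as in Proposition \ref{prop ray}. This produces a test function $\varphi$, supported outside $\overline\Omega\times\R$, which is the same for both potentials. For $M$ large, \eqref{dual}, \eqref{apriori} and Lemma \ref{lem refl} give
\[
\langle u_{a_j},\varphi\rangle=\lambda^{-2n}\Big(\prod_{m=1}^n\frac{\alpha_j(P_m)}{4\kappa_m^2}\Big)\big(1+\beta_j\lambda^{-1}+O(\lambda^{-2})\big),\qquad j=1,2,
\]
where $\beta_j$ is the ratio of the first two amplitudes at $(x_0,0)$.

The left hand sides agree by \eqref{holmgren}. Comparing leading terms for each number of reflections up to $n$, we get $\alpha_1(P_m)=\alpha_2(P_m)$ for $1\le m\le n$. Varying $\theta_0$ shows that $\alpha_1=\alpha_2$ on the facets near these points. So, for thin tubes, the leading amplitudes along $\gamma$ and the terms $\rho$ in \eqref{B23} are the same for both potentials.

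We follow the difference of the two amplitude ratios backward along $\gamma$. By \eqref{transport}, it gains $\frac1{2i}\int p\,ds$ along each chord. By Lemma \ref{lem refl}, it is unchanged at a transmission, and it gains $-\partial_\nu p/(2i\kappa_m\alpha_1)$ at a reflection. Therefore
\[
0=2i(\beta_1-\beta_2)=\sum_{m=0}^n\int_{[P_m,P_{m+1}]}p\,ds-\sum_{m=1}^n\frac{\partial_\nu p(P_m)}{\kappa_m\alpha_1(P_m)} .
\]
The same identity holds with $n$ replaced by any smaller number, and \eqref{chords} follows.

\noindent{\bf Step 3.} The billiard map of $D$ preserves the finite measure $(\theta\cdot\nu)\,dP\,d\theta$. By the theorems of Poincar\'e and Fubini, almost every $x_0$ has the following two properties, which involve only $D$. First, $x_0$ lies in the hyperplane of no facet. Second, for almost every $\theta_0$ whose ray meets $D$, all $P_m$ are interior points of facets, and $(P_m,\theta_m)\to(P_0,\theta_0)$ along a subsequence. Fix such an $x_0$.

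Passing to the limit in \eqref{chords} along this subsequence gives $\partial_\nu p(P_0)=0$. Such points $P_0$ are dense in the facets visible from $x_0$. Hence $\partial_\nu p=0$ on those facets, and the chord integrals in \eqref{chords} vanish whenever $P_m$ lies on one of them.

Use the coordinates of Section \ref{sec rec} and the functions \eqref{JM}. Let $U$ be the set of $\eta$ for which the line $(0,\eta)$ enters and leaves $D$ through interior points of facets. Both integrals in \eqref{moment} are smooth near $\{0\}\times U$.

Let $\eta\in U$ be one of the recurrent directions above, and let $(y_m,\eta_m)\to(0,\eta)$ be the lines of the returning chords. Since the facets are flat, as $\theta_0$ varies the line of the $m$-th chord sweeps out an open piece of the pencil through the fixed point $P_m-t_m\theta_m$. Let $z_m$ be the last coordinate of this point. Then $z_m\to-\infty$ along the subsequence, and the pencil is $\{y+z_m\eta=\mathrm{const}\}$. The function $J$ vanishes on that open piece, so
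\[
\big(\partial_y-z_m^{-1}\partial_\eta\big)^\beta J(y_m,\eta_m)=0\quad\mbox{for every }\beta .
\]
In the limit, $\partial_y^\beta J(0,\eta)=0$. By continuity this holds for all $\eta\in U$. By \eqref{moment}, on each component of $U$,
\begin{equation}\label{poly}
M_0=0,\qquad M_j\mbox{ is a polynomial of degree less than }j\quad(j\ge1).
\end{equation}

\noindent{\bf Step 4.} The components $U_i$ of $U$ are finitely many open convex sets, one for each pair of entry and exit facets that occurs. Their closures cover the convex set $\overline U$ of all $\eta$ whose lines meet $D$. For $\eta\in\overline U_i$, the line $(0,\eta)$ meets $D$ in a segment $z_-(\eta)\le z\le z_+(\eta)$, where $z_\pm$ are Lipschitz on $\overline U_i$. Call $U_i$ \emph{null} if $p=0$ on the lines $(0,\eta)$, $\eta\in U_i$. As in Lemma \ref{lem moment}, this holds once all $M_j$ vanish on $U_i$.

Take $\eta_0\in\partial\overline U$. Its line meets $D$ in a single point, of height $z_0$. Indeed, a longer intersection would lie in a facet, whose hyperplane would then contain $x_0$. Choose $U_i$ with $\eta_0\in\overline U_i$. On $U_i$,
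\[
\int(z^{-1}-z_0^{-1})^jp(z\eta,z)\,dz=O(|\eta-\eta_0|^{j+1}).
\]
By \eqref{poly}, the left hand side is a polynomial of degree less than $j$. So it is zero for every $j$, and $U_i$ is null.

Now let $U_i$ be null and $\eta_1\in\overline U_i\cap\overline U_k$. Each point of the chord over $\eta_1$ is a limit of points of an open subset of $D$ on which $p=0$. Since $p$ is smooth on $D$, it vanishes to infinite order on that chord. Hence $M_j=O(|\eta-\eta_1|^l)$ on $U_k$ for every $l$. By \eqref{poly}, all $M_j$ vanish on $U_k$, so $U_k$ is null. Since $\overline U$ is connected, every component is null, and $p=0$. \qed

\section{Concluding remarks}

We have shown that multiple reflections allow one point source to determine a potential, with no nonvanishing condition on the initial data. The reflections may come from the walls of a cavity or from the boundary of the unknown body. Differentiating \eqref{isp} twice in time shows that Theorem \ref{thm unique}(a) also covers the source $p(x)\partial_t^2u_0$. This is the linearization, at a constant background, of the wave speed problem that motivates \cite{N}.

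Proposition \ref{prop flat} needs some hypothesis on the cavity. In a three-dimensional ball, every ray from $x_0$ stays in a plane containing the center and $x_0$, so $\calO$ lies in a hypersurface. We do not know whether uniqueness itself needs any hypothesis. The numbers $m$, $T$ and $C$ in Theorem \ref{thm stable} come from a compactness argument and are not explicit. Finally, the method does not apply to a smooth potential in free space, since no reflection of finite order is then available.

\end{document}
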